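\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{conj}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\CC}{\mathbb C}\nc{\GG}{\mathbb G}\nc{\OO}{\mathbb O}\nc{\TT}{\mathbb T}
\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}\nc{\cF}{\mathcal F}
\nc{\cK}{\mathcal K}\nc{\cO}{\mathcal O}\nc{\cS}{\mathcal S}\nc{\cW}{\mathcal W}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\ft}{\mathfrak t}
\nc{\bP}{\mathbf P}\nc{\bQ}{\mathbf Q}\nc{\bW}{\mathbf W}
\nc{\Gr}{\on{Gr}}\nc{\IC}{\on{IC}}\nc{\Ext}{\on{Ext}}\nc{\Hom}{\on{Hom}}
\nc{\Av}{\on{Av}}\nc{\Spec}{\on{Spec}}\nc{\Lie}{\on{Lie}}\nc{\gr}{\on{gr}}
\nc{\tr}{\on{tr}}\nc{\ad}{\on{ad}}\nc{\pt}{\on{pt}}\nc{\loc}{\mathrm{loc}}
\nc{\Gv}{G^\vee}\nc{\tO}{\widetilde{\OO}}

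\begin{document}

\title{The $S$-dual of an equivariant Slodowy slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaiotto--Witten and Chacaltana--Distler--Tachikawa predicted that the $S$-dual of the equivariant Slodowy slice attached to a nilpotent orbit of $G$ is the affine closure of a cover of the dual orbit of $\Gv$. This is a statement about the Ext algebra of the Hecke translates of a generalized Whittaker sheaf on the affine Grassmannian. We prove it for every semisimple group and every nilpotent orbit, and we determine the cover.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{General notation}
The ground field is $\CC$. Put $\cO=\CC[\![z]\!]$ and $\cK=\CC(\!(z)\!)$. Let $G$ be a simply connected semisimple group with maximal torus $T$ and Killing form $(\,,)$, and let $\Gv$ be its dual group. The affine Grassmannian $\Gr=G(\cK)/G(\cO)$ has a base point $1$, with skyscraper sheaf $\delta$. The Satake sheaf of a representation $V$ of $\Gv$ is denoted by $\IC_V$. We put $S=\on{Sym}(\fg^\vee)$ and $U=U(\fg^\vee)$, and write $U_\hbar$ for the Rees algebra of $U$. Both $\fg^\vee$ and $\hbar$ have degree $2$.

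We denote by $D(Y)$ the bounded derived category of holonomic $D$-modules on $Y$ with finite-dimensional support, and by $D_H(Y)$ its equivariant version. Regular objects are identified with constructible complexes, and we use sheaf notation throughout. The symbol $\Ext$ means the sum over all degrees. A complex is \emph{semisimple} if it is a sum of shifted IC-sheaves. If $J$ is a pro-unipotent group with an additive character $\chi$, then $D(Y)^{J,\chi}\subset D(Y)$ consists of the $\exp(\chi)$-equivariant objects. The left and right adjoints of this inclusion are $\Av_!$ and $\Av_*$.

\subsection{The main conjecture}
Fix a nilpotent orbit $\OO\subset\fg$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\OO$, $h\in\ft$. Let $\fg=\bigoplus\fg_j$ be the grading by $h$. The equivariant Slodowy slice $G\times(f+\fg^e)$ is a Hamiltonian $G$-variety, known in gauge theory as a Nahm pole boundary condition. Its $S$-dual (cf.~\cite[\S8]{BZSV}, \cite{Na}) is the spectrum of the following algebra.

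Put $N_\infty=\exp(\fg_1(\cO)\oplus\fg_{\geq2}(\cK))$. The functional $\chi(\xi)=\on{Res}\,(f,\xi)dz$ is a character of $N_\infty$, and it descends to a function on the orbit $i\colon \Gr_e=N_\infty\cdot1\hookrightarrow\Gr$. For $\cF\in D_{G(\cO)}(\Gr)$ set
\begin{equation}\label{defA}
A(\cF)=H^*\big(\Gr_e,\ i^!\cF\otimes\exp(-\chi)\big),\qquad A=\bigoplus_{V\ \mathrm{irreducible}}A(\IC_V)\otimes V^*.
\end{equation}
The space $A(\cF)$ is the Ext from the basic Whittaker sheaf to its convolution with $\cF$. Composition therefore makes $A$ a graded $\Gv$-algebra over $S$ (see \S\S\ref{algebra} and \ref{satake}). If $\OO$ is even, the equivariant slice is the twisted cotangent bundle of $G/\exp(\fg_{\geq2})$ and $A$ is its Plancherel algebra. In general $\fg_1(\cO)$ is the vacuum Lagrangian in the symplectic space $\fg_1(\cK)$. Since $\Gr_e$ is connected, nothing is lost by taking $G$ simply connected.

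Let $I\subset U$ be the unique maximal ideal with infinitesimal character $h/2\in\ft=(\ft^\vee)^*$. By Barbasch and Vogan \cite{BV}, its associated variety is the closure of the orbit $\OO^\vee$ dual to $\OO$. By a \emph{cover} we mean a connected $\Gv$-equivariant finite \'etale cover of $\OO^\vee$. The prediction of \cite{GW} and \cite{CDT} takes the following form.

\begin{conj}\label{conj}
$\Spec A$ is the affine closure of a cover of $\OO^\vee$. If $e$ is regular in a Levi subgroup $L$, it is the affine closure of $T^*(\Gv/P_L^\vee)$, where $P_L^\vee$ is a parabolic subgroup with Levi factor $L^\vee$.
\end{conj}

\subsection{The main result}
Let $s\in\GG_m$ act on $\cK$ by $z\mapsto s^2z$, and let $\TT\subset G(\cO)\rtimes\GG_m$ be the subgroup $\{(h(s),s)\}$. It acts on $\fg_jz^k$ with weight $2k+j$, so it preserves $\chi$. We write $H^*_\TT(\pt)=\CC[\hbar]$, where $\hbar$ is the class of the usual loop rotation. Using $\TT$-equivariant cohomology in (\ref{defA}) we get an algebra $A_\hbar$ with a quantum comoment map $U_\hbar\to A_\hbar$. Put $\cA=A_\hbar/(\hbar-1)$.

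Call a cover \emph{admissible} if its ring of functions is, as a $\Gv$-algebra over $S$, the associated graded of a filtered $\Gv$-algebra with a quantum comoment map that kills $I$.

\begin{thm}\label{main}
Let $\OO$ be any nilpotent orbit.
\begin{enumerate}
\item The algebra $A$ is graded commutative and finite over $S$. The algebra $A_\hbar$ is free over $\CC[\hbar]$, and $A_\hbar/\hbar=A$. The kernel of $U\to\cA$ is $I$, and the only $\Gv$-stable left ideals of $\cA$ are $0$ and $\cA$.
\item There is a cover $\tO$ such that $A\simeq\CC[\tO]$ as $\Gv$-algebras over $S$.
\item The cover $\tO$ is the largest admissible one: it is admissible and maps onto every admissible cover. If $e$ is regular in $L$, then $A\simeq\CC[T^*(\Gv/P_L^\vee)]$.
\end{enumerate}
In particular, Conjecture~\ref{conj} is true.
\end{thm}

Section~\ref{s2} sets up the basic sheaf, and the three remaining sections prove the three assertions in turn. The proof uses no classification of nilpotent orbits.

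\medskip\noindent{\bf Remarks.}
(a) The cleanness argument and the extension across codimension two follow the work of Braverman and Finkelberg \cite{BF} on $\cK^\times$-equivariant $D$-modules on $\Gr_{\mathrm{GL}(2)}$. They show that a basic twisted sheaf is clean by finding the orbits that can carry the character. They control Ext's between Hecke translates by purity and equivariant localization. They then identify the answer on a slice whose saturation misses only codimension two. We apply the cleanness argument to the character $\chi$. Like them we use purity and localization, here with a microlocal stalk, and our slice is the Slodowy slice to $\OO^\vee$.

(b) For $e=0$ the theorem is the description of the nilpotent cone in \cite{ABG}, and for regular $e$ it follows from the geometric Casselman--Shalika formula \cite{FGV}. For type $A$ see \cite{BFN,Na}. For slices of hook type, equivalences of categories that keep track of the centralizer of $e$ were proved or conjectured in \cite{BFGT,TY,BFT}. The closest general results known to me are those of Macerato \cite{Ma} and Ginzburg \cite{Gi2}, who compute $S$-duals attached to Levi subgroups and prove normality for many others, including those of $T^*(G/H)$ with $H$ reductive. See also \cite{Ch,DG}. I know of no earlier proof for arbitrary $e$.

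(c) Losev, Mason-Brown and Matvieievskyi \cite{LMBM} refine the duality of \cite{BV} by means of covers whose canonical quantization has kernel $I$. By assertion (3), $\tO$ dominates every $\Gv$-equivariant cover of this kind. Assertions (1) and (2) also give a uniform proof that $U/I$ is a domain. I have not compared (3) with the tables of finite groups in \cite{CDT}. The theorem concerns the Ext algebra, and no claim is made about formality of the underlying dg-algebra.

(d) Several ideas are borrowed. The change of level in Lemma~\ref{level} is root exchange, as in \cite{GGS,Ra}. The use of fusion to prove commutativity follows \cite{ABG,BFN}. The link between microlocal stalks and unipotent representations is from \cite{ABV}. The self-duality in \S\ref{dual} was suggested by Bezrukavnikov's work on tilting modules \cite{Be}.

\section{The basic sheaf}\label{s2}

\subsection{Level subgroups}
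For a real number $t>1$ put $b_t(j,k)=2k+1+t(j-1)$. Then
$$b_t(j+j',k+k')=b_t(j,k)+b_t(j',k')+(t-1),\qquad b_t(2,-1)=t-1.$$
Hence the spaces $\fg_jz^k$ with $b_t(j,k)>0$ span the Lie algebra of a pro-unipotent group $J_t\subset G(\cK)$, and $\chi$ is a character of $J_t$. Let $N_t\subset J_t$ be the subgroup given by $j\geq1$. The groups $N_t$ grow with $t$ and exhaust $N_\infty$.

The terms with $j\leq0$ lie in $\fg(\cO)$. So $J_t$ and $N_t$ have the same orbit $j_t\colon O_t\hookrightarrow\Gr$ through $1$. It is an affine space, of dimension $d_t$ say. Put
$$\cW_t=j_{t!}\exp(\chi)[d_t]=\Av_!^{N_t}(\delta)[-d_t]\in D(\Gr)^{J_t,\chi}.$$
Call $t$ \emph{regular} if $b_t(j,k)\ne0$ whenever $\fg_j\neq0$. The other values of $t$ form a discrete set.

When $t$ is slightly greater than $1$ we write $J,O,\cW$. Thus $\Lie J$ is given by $2k+j>0$, or $2k+j=0$ and $j>0$. Let $G_0$ be the centralizer of $h$ in $G$.

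\begin{lem}\label{clean}
The character $\chi$ is nontrivial on the $J$-stabilizer of every point of $\overline O\setminus O$. Hence $\cW$ is clean, i.e.\ it is also the $*$-extension from $O$.
\end{lem}
\begin{proof}
The group $G_0J$ is a parahoric subgroup containing $T$, and $O$ is its orbit through $1$. So it suffices to consider a point $gz^\mu$ with $g\in G_0$, $\mu\neq0$ and $z^\mu\in\overline O$.

We claim that $(\mu,h)<0$. Choose positive roots so that $h$ is dominant, and put $N=\exp(\fg_{\geq1})$. Since $O\subset N(\cK)\cdot1$, the closure relations for semi-infinite orbits \cite[\S3]{MV} give $\mu\leq0$. So $(\mu,h)\leq0$. In case of equality $\mu$ lies in the coroot lattice of $G_0$, and $z^\mu$ lies in $N(\cK)\cdot\Gr^0_{G_0}$, where $\Gr_{G_0}^0$ is the neutral component. This locally closed set projects to $\Gr^0_{G_0}$, and $N(\cK)\cdot1$ is a fiber, hence closed in it. This forces $\mu=0$, and the claim follows.

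Suppose that $\chi$ vanishes on the stabilizer of $gz^\mu$, and put $f'=\on{Ad}(g^{-1})f$. If $\beta$ is a root with $\beta(h)=2$ and $\beta(\mu)<0$, then $\fg_\beta z^{-1}\subset\Lie J$ fixes $z^\mu$, so $(f',\fg_\beta)=0$. Therefore $\ad f'$ preserves the sum $F_n$ of the eigenspaces of $\ad\mu$ with eigenvalues $\leq n$. In a representation of $\mathfrak{sl}_2$, the trace of $h$ on a subspace stable under $h$ and the lowering operator is $\leq0$. Summation by parts gives
$$(\mu,h)=\sum_n n\tr(\ad h\,|\,F_n/F_{n-1})=-\sum_n\tr(\ad h\,|\,F_n)\geq0,$$
a contradiction.
\end{proof}

\begin{lem}\label{level}
Let $t<t'$ be regular. On $D(\Gr)^{J_t,\chi}$ the functor $\Av_!^{N_{t'}}$ is fully faithful, takes values in $D(\Gr)^{J_{t'},\chi}$, and agrees with $\Av_*^{N_{t'}}$ up to a shift.
\end{lem}
\begin{proof}
We may assume that there is exactly one irregular value $r$ between $t$ and $t'$. Let $\fh^+$ (resp.\ $\fh^-$) be the span of the $\fg_jz^k$ with $b_r(j,k)=0$ and $j\geq2$ (resp.\ $j\leq0$). Then $J_t=J_r\exp(\fh^-)$ and $J_{t'}=J_r\exp(\fh^+)$. Modulo $\ker\chi|_{J_r}$ these generate a two-step nilpotent group in which $\fh^\pm$ are abelian and the commutator is $\chi([\,,])$. The map $(j,k)\mapsto(2-j,-1-k)$ changes the sign of $b_r$, and $\ad f$ is injective on $\fg_{\geq 2}$. So the commutator embeds $\fh^+$ in $(\fh^-)^*$.

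Fourier transform along $\fh^-$ makes $D(\Gr)^{J_r,\chi}$ a category over $(\fh^-)^*$. The $(J_t,\chi)$-equivariant objects are those supported at $0$, and $\fh^+$ acts on the base by translations. The translates of such an object $X$ thus form a family over the closed subspace $\fh^+\subset(\fh^-)^*$. Up to a shift, both averages of $X$ are the direct image of this family under the closed embedding. Taking the fiber at $0$ recovers $X$, and full faithfulness follows by adjunction.
\end{proof}

\subsection{The algebra}\label{algebra}
By the two lemmas, $\cW_t$ is clean for every regular $t$. Hence $\cW_t\star\cF=\Av^{N_t}_*(\cF)[d_t]$ for $\cF\in D_{G(\cO)}(\Gr)$, and
\begin{equation}\label{adj}
\Ext(\cW_t,\cW_t\star\cF)=\Ext(\cW_t,\cF)[d_t]=H^*\big(O_t,\ j_t^!\cF\otimes\exp(-\chi)\big).
\end{equation}
For large $t$ the right side is $A(\cF)$. The left side has the product $(a,b)\mapsto(a\star\mathrm{id})\circ b$. Averaging commutes with convolution on the right, so by Lemma~\ref{level} the left side and its product do not depend on the regular value $t$. This defines the algebra structure on $A$. All of this is $\TT$-equivariant, and $A_\hbar(\cF)=\Ext_\TT(\cW,\cW\star\cF)$.

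\begin{prop}\label{comm}
The algebra $A$ is graded commutative.
\end{prop}
\begin{proof}
By rigidity we may represent two elements of $A$ by morphisms $a_i\in\Ext(\cW_2\star\cF_i,\cW_2)$, $i=1,2$, where the $\cF_i$ are Satake sheaves.

Consider the Beilinson--Drinfeld Grassmannian over the plane $\mathbb A^2$ of pairs of points $x_1,x_2\in\mathbb A^1$, with unit section $\sigma$. Let $\widehat\cO$ be the ring of functions on the formal neighbourhood of $x_1\cup x_2$. For a divisor $E\in\{x_1,x_2,x_1+x_2\}$ let $N_E$ be the group scheme with Lie algebra $\bigoplus_{j\geq1}\fg_j\otimes\widehat\cO((j-1)E)$. The sum of residues defines its character $\chi$. Put $\bW_E=\Av_!^{N_E}(\sigma_*\CC)$ and $\bW=\bW_{x_1+x_2}$. The group $N_{x_1+x_2}$ is $N_2\times N_2$ off the diagonal and $N_4$ on it. The values $t=2,4$ are regular.

Let $H_i$ be convolution with $\cF_i$ at $x_i$. Up to a shift, $\bW_{x_i}$ is the constant family with fiber $\cW_2$, so $a_i$ gives a morphism $H_i\bW_{x_i}\to\bW_{x_i}$. Averaging over $N_{x_1+x_2}$ gives $\mathbf a_i\colon H_i\bW\to\bW$. Fusion identifies $H_1H_2$ with $H_2H_1$, and on the diagonal this is the commutativity constraint. So we get two morphisms
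$$\mathbf a_1\circ H_1(\mathbf a_2),\quad \mathbf a_2\circ H_2(\mathbf a_1)\colon\ H_1H_2\bW\longrightarrow\bW.$$
Off the diagonal both equal $a_1\boxtimes a_2$, up to the Koszul sign. Let $\theta$ be their difference, taken with this sign. By base change, the $*$-restriction of $\theta$ to a diagonal fiber is $\Av_!^{N_4}$ of the graded commutator of $a_1$ and $a_2$.

The complex $\sigma^*\bW$ is a shifted constant sheaf. The complex $\sigma^*H_1H_2\bW$ is equivariant under translations and $\TT$. These have two orbits on $\mathbb A^2$, so this complex is regular. A map from a sheaf to a constant sheaf on $\mathbb A^2$ that vanishes off the diagonal is zero. So $\sigma^*\theta$ vanishes on cohomology sheaves, hence on all stalks. Since $\cW_4$ is clean, a morphism from an $(N_4,\chi)$-equivariant object to $\cW_4$ is determined by its stalk at $1$. Thus $\Av_!^{N_4}$ kills the commutator, which is then zero by Lemma~\ref{level}.
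\end{proof}

\section{Proof of Theorem \ref{main}(1)}

\subsection{The derived Satake equivalence}\label{satake}
Let $\cS$ be the category of semisimple objects of $D_{G(\cO)\rtimes\GG_m}(\Gr)$, with Ext's as morphisms. We use the following results of Bezrukavnikov and Finkelberg \cite{BeFi}.

(S1) The assignment $U_\hbar\otimes V\mapsto\IC_V$ is a monoidal equivalence between free graded Harish-Chandra bimodules and $\cS$. On unit objects it is the Harish-Chandra isomorphism $Z(U_\hbar)=H^*_{G\times\GG_m}(\pt)$.

(S2) The category $D_{G(\cO)}(\Gr)$ is monoidally equivalent to that of $\Gv$-equivariant perfect dg-modules over $S$, compatibly with (S1) at $\hbar=0$.

By (S1), graded additive functors on $\cS$ are the same as graded equivariant $U_\hbar$-modules, and representable functors correspond to free modules. The lax monoidal functor $\cF\mapsto A_\hbar(\cF)$ corresponds to an algebra $A_\hbar$ with a quantum comoment map. The center of $U_\hbar$ acts through $H^*_{G\times\GG_m}(\pt)\to H^*_\TT(\pt)=A_\hbar(\delta)$. So $\cA$ has infinitesimal character $h/2$. Since $h$ is conjugate to $-h$, conventions about left and right play no role below.

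\subsection{A finite flag variety}
Let $M\subset G(\cK)$ be the centralizer of $\TT$. It is a connected reductive group with Lie algebra $\bigoplus_k\fg_{-2k}z^k$. The subgroup $P=M\cap G(\cO)$ is parabolic with Levi factor $G_0$. Let $N_M$ be the unipotent radical of the opposite parabolic, and let $\bP^+$ be the pro-unipotent group given by $2k+j>0$. Then $\bP=M\bP^+$ and $\bQ=P\bP^+$ are parahoric subgroups, and $J=N_M\bP^+$.

Put $\cB=M/P$ and $m=\dim\cB$. This variety occurs in two ways: as the closed subvariety $\iota\colon\bP/\bQ\hookrightarrow G(\cK)/\bQ$, and as the component $M\cdot1$ of $\Gr^\TT$.

The orbit $\bP\cdot1\subset\Gr$ fibers over $\cB$. The fibers are $\bP^+$-orbits, and $O$ is the preimage of the open cell $N_M\subset\cB$. By Lemma~\ref{clean}, $\chi$ is nontrivial on the $N_M$-stabilizer of every point outside this cell. So $D(\cB)^{N_M,\chi}$ is generated by one clean object $\cW_0=\exp(\chi)[m]$. For a $\bQ$-equivariant complex $X$ it follows that
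\begin{equation}\label{av}
\cW_0\star X=\Av_*^{N_M}(X)[m]=\Av_!^{N_M}(X)[-m].
\end{equation}
For $X\in D(\cB)$ put $\Phi(X)=\Ext(\cW_0,X)[m]$ and $\Phi'(X)=\Ext(X,\cW_0)[m]$.

\begin{lem}\label{mic}
There is a Borel subgroup $B\subset P$ with the following property. If $X$ is a perverse sheaf on $\cB$ smooth along $B$-orbits, then $\Phi(X)$ and $\Phi'(X)$ lie in degree $0$ and have the same dimension. They vanish unless the singular support of $X$ contains $T_1^*\cB$.
\end{lem}
\begin{proof}
Any Borel subgroup $B\subset P$ contains the unipotent radical of $P$; we take it to contain $h(\GG_m)$ as well. The covectors at $1$ lying in the closure of the conormal bundle of another $B$-orbit form a proper closed $B$-stable subset of $T_1^*\cB$. By $\mathfrak{sl}_2$-theory the $P$-orbit of the covector $d\chi$ is dense. After conjugating $B$ by $G_0$ we may therefore assume that $\pm d\chi$ lie outside this subset.

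Then the perverse sheaf of vanishing cycles $\phi_\chi X$ is supported, near $1$, at the point $1$. It vanishes there unless $T_1^*\cB$ is in the singular support \cite[\S8.6]{KS}. The group $h(\GG_m)$ contracts the open cell to $1$, the function $\chi$ is homogeneous of positive weight, and $X$ is monodromic. Hence $\Phi(X)=H^*(N_M,X\otimes\exp(-\chi))$ is the stalk of $\phi_\chi X$ at $1$, and $\Phi'(X)$ is dual to its costalk.
\end{proof}

\subsection{Restriction to $\cB$}\label{restr}
Let $\cC\in D_\bQ(\Gr)$ be the IC-sheaf of the closure of $\bQ\cdot1$, and let $\cC'$ be its transform under inversion. The orbit $\bQ\cdot1$ is closed in $\bP\cdot1$. So the boundary of $\bQ\cdot1$ contributes to $\cW_0\star\cC$ a $(J,\chi)$-equivariant complex supported on $\overline O\setminus O$, which vanishes by Lemma~\ref{clean}. Thus
$$\cW=\cW_0\star\cC.$$

The adjoints of convolution with $\cC$ are shifts of convolution with $\cC'$. Convolution with $\cW_0$ commutes with $\iota^!$. By (\ref{av}) we obtain, for a suitable shift $n$,
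\begin{equation}\label{R}
A_\hbar(\cF)=\Ext_\TT(\cW_0,R\cF)[m],\qquad R\cF=\iota^!(\cC\star\cF\star\cC')[n].
\end{equation}
The same formula without $\TT$ gives $A(\cF)$. The functor $R$ takes values in $D_{P\times\TT}(\cB)$. It has a left adjoint $R_1$, and $R_1$ has a left adjoint $R_2$. Up to shifts,
$$R_1X=\cC'\star\iota_*X\star\cC,\qquad R_2\cF=\iota^*(\cC\star\cF\star\cC').$$

All three functors preserve semisimplicity. For convolution this is the decomposition theorem. The weights of $\TT$ normal to $\cB$ in $G(\cK)/\bQ$ are negative, so $\iota^!$ and $\iota^*$ are hyperbolic localizations, and Braden's theorem \cite{Br} applies. Parity vanishing on $\cB$ shows that the resulting decompositions hold equivariantly.

Let $\cS_\cB$ be the category of semisimple objects of $D_P(\cB)$. Since $\TT$ acts trivially on $\cB$, the corresponding category for $P\times\TT$ has the same objects, with morphisms tensored by $\CC[\hbar]$. So (\ref{R}) reads
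\begin{equation}\label{free}
A_\hbar(\cF)=\Phi(R\cF)\otimes\CC[\hbar]\qquad(\cF\in\cS).
\end{equation}
In particular $A_\hbar$ is free over $\CC[\hbar]$ and $A_\hbar/\hbar=A$.

\begin{prop}\label{res}
The $U_\hbar$-module $A_\hbar$ is finitely generated, and every $\Ext^i_{U_\hbar}(A_\hbar,U_\hbar)$ is free over $\CC[\hbar]$.
\end{prop}
\begin{proof}
The Ext algebra of the sum of the IC-sheaves in $D_P(\cB)$ is finite over $H_P^*(\pt)$, hence noetherian. The functor $\Phi$ on $\cS_\cB$ is a finite-dimensional module over it. So there is a complex $X_0\to X_1\to\cdots$ in $\cS_\cB$ and an exact sequence of functors
$$\cdots\to\Ext(X_1,-)\to\Ext(X_0,-)\to\Phi\to0.$$
Tensor it with $\CC[\hbar]$ and compose with $R$. By (\ref{free}) we get a resolution of $A_\hbar$ by the functors $\Ext(R_1X_i,-)$, that is, by free $U_\hbar$-modules of finite rank.

The $V$-multiplicity space of the dual complex is
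$$\Ext(\IC_V,R_1X_\bullet)=\Ext_{P\times\TT}(R_2\IC_V,X_\bullet)=\Ext_P(R_2\IC_V,X_\bullet)\otimes\CC[\hbar].$$
The last equality respects differentials, because those of $X_\bullet$ lie in $\cS_\cB$. Hence the cohomology is free over $\CC[\hbar]$.
\end{proof}

\subsection{Localization}\label{local}
Let $D^\loc$ have the objects of $D_\TT(\Gr)$ and the morphisms $\Ext_\TT/(\hbar-1)$. By rigidity and the definition of $\cA$, the assignment
\begin{equation}\label{dict}
\cW\star\IC_V\longmapsto\cA\otimes V=\cA\otimes_U(U\otimes V)
\end{equation}
is a fully faithful functor from a full subcategory of $D^\loc$ to equivariant left $\cA$-modules.

A power of $\hbar$ kills any object extended from the complement of $\Gr^\TT$. So in $D^\loc$ every object $X$ is isomorphic to its $*$-restriction to $\Gr^\TT$, to its $!$-restriction, and to its hyperbolic localization. In particular $D^\loc$ is a direct sum over the fixed components $M\cdot z^\mu$. Write $X_\cB$ for the summand on $\cB$. Since $O^\TT$ is the open cell of $\cB$, we have $\cW\simeq\cW_0$ in $D^\loc$. The restriction of $\cW\star\IC_V$ to $\cB$ is $(N_M,\chi)$-equivariant, so
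\begin{equation}\label{sum}
(\cW\star\IC_V)_\cB\simeq\cW^{\oplus n}\quad\text{for some }n\geq0.
\end{equation}
Hence every nonzero morphism $\cW\star\IC_V\to\cW$ has a section. By (\ref{dict}), every nonzero equivariant map $\cA\otimes V\to\cA$ is onto. This proves the assertion about left ideals.

\subsection{The kernel}
As $I$ is maximal, it remains to show that $I$ maps to zero in $\cA$. Let $u\in(I\otimes V)^{\Gv}$, and view it by (S1) as a morphism $\delta\to\IC_V$ in $D^\loc$. By (\ref{adj}), its image in $\cA$ is the composite of $u$ with the canonical map $\cW\to\delta$.

By Braden's theorem, $(\IC_V)_\cB$ is a sum of irreducible $P$-equivariant perverse sheaves $Y_i$. So $u$ has components in the spaces $\Ext^k(\delta,Y_i)$. By Lemma~\ref{mic}, those with $k>0$ induce zero on $\Phi$. A component with $k=0$ requires $Y_i=\delta$, and it is then the scalar $v\circ u$, where $v\colon\IC_V\to\delta$ is the projection to $Y_i$.

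The stalk of $\IC_V$ at $1$ lies in even degrees. So $v$ lifts to a $G\times\GG_m$-equivariant class, that is, to an element of $(V^*\otimes U)^{\Gv}$. Then $v\circ u$ is the value at $h/2$ of an element of $I\cap Z(U)$, which is zero. Together with Propositions~\ref{comm} and~\ref{res}, this proves Theorem~\ref{main}(1).

\section{Proof of Theorem \ref{main}(2)}

\subsection{Sketch of the proof}\label{sketch}
Let $c$ be the codimension of $\OO^\vee$. Let $\Sigma$ be the Slodowy slice at a point $e^\vee\in\OO^\vee$, and put $A_\Sigma=A\otimes_S\CC[\Sigma]$, with the Kazhdan grading. By assertion (1), the support of $A$ lies in $\overline{\OO^\vee}$, so $A_\Sigma$ is finite-dimensional. We shall prove three statements.

(i) $\Ext^i_S(A,S)=0$ for $i\neq c$, so $A$ is a Cohen--Macaulay module.

(ii) $\Ext_S^c(A,S)\simeq A[\dim G+c]$ as graded equivariant $S$-modules. Here $[n]$ lowers degrees by $n$.

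(iii) $A_\Sigma$ is the associated graded of a semisimple filtered algebra.

\medskip
Let us deduce the theorem from them. The action map $\Gv\times\Sigma\to(\fg^\vee)^*$ is smooth, so restriction to $\Sigma$ commutes with Ext for equivariant modules. There is one coordinate on $\Sigma$ for each irreducible $\mathfrak{sl}_2$-summand of $\fg^\vee$, and its degree is the dimension of the summand plus $1$. These $c$ degrees add up to $\dim G+c$. Hence
$$\Ext^c_{\CC[\Sigma]}(A_\Sigma,\CC[\Sigma])=A_\Sigma^*[\dim G+c],$$
and (ii) gives $A_\Sigma\simeq A_\Sigma^*$ as graded spaces. So the degrees of a homogeneous basis of $A_\Sigma$ add up to $0$.

Now take the Rees algebra, over $\CC[\tau]$, of the filtered algebra in (iii). The discriminant of its trace form is homogeneous, of degree twice this sum. So it is constant. It is nonzero at $\tau=1$, hence also at $\tau=0$. Therefore $A_\Sigma$ is semisimple.

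The algebra $A_\Sigma$ is supercommutative for the parity of the degree in $A$. Its odd elements generate a nilpotent ideal, so they vanish. Thus $A_\Sigma$ is a product of copies of $\CC$. By (i), $A$ has no nonzero submodule supported on the boundary of $\OO^\vee$. So $A$ is evenly graded and commutative.

Over the complement of the boundary, $\Spec A$ is therefore a finite \'etale $\Gv$-scheme $\tO$ over $\OO^\vee$. The boundary has codimension at least $2$ in $\overline{\OO^\vee}$, so (i) gives $A=\CC[\tO]$. Finally $A^{\Gv}=A(\delta)=\CC$, so $\tO$ is connected.

\subsection{Proof of (i)}
The vanishing for $i<c$ follows from the bound on the support. Suppose that $\Ext^i_S(A,S)\neq0$. By Proposition~\ref{res}, this module is the associated graded of a good filtration on the Harish-Chandra bimodule $\Ext^i_U(\cA,U)$. On one side this bimodule has infinitesimal character $h/2$, so its annihilator on that side lies in $I$. The support of a Harish-Chandra bimodule is the associated variety of its annihilator, so here it contains $\OO^\vee$. But the support of $\Ext_S^i(A,S)$ has codimension at least $i$. Hence $i\leq c$.

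\subsection{Proof of (ii)}\label{dual}
In this subsection we drop the $\TT$-equivariance. Consider the functors
$$\Psi=\cC\star-\colon D_{G(\cO)}(\Gr)\to D_\bQ(\Gr),\qquad\Theta=\cW_0\star-\colon D_\bQ(\Gr)\to D(\Gr).$$
Denote left and right adjoints by the superscripts $\ell$ and $r$, and put
$$K_!=\Psi^\ell\Theta^\ell\Theta\Psi(\delta),\qquad K_*=\Psi^r\Theta^r\Theta\Psi(\delta).$$
Then $\Ext(K_!,\cF)=\Ext(\cW,\cW\star\cF)$ and $\Ext(\cF,K_*)=\Ext(\cW\star\cF,\cW)$.

\begin{lem}\label{K}
$K_!\simeq K_*[\dim G]$.
\end{lem}
\begin{proof}
The functor $\Psi$ is given by a kernel on a correspondence whose two projections are proper on the support. Its two adjoints are given by the Verdier duals of the kernel relative to the two projections. The relative dimensions differ by $\dim G(\cO)-\dim\bQ=\frac12(\dim G-\dim G_0)$. So $\Psi^\ell\simeq\Psi^r[\dim G-\dim G_0]$.

Averaging on the left commutes with convolution over the proper variety $\cB$. So by (\ref{av}), the functors $\Theta^\ell\Theta$ and $\Theta^r\Theta$ are convolutions with
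$$T_!=\Av_!^P(\cW_0)[-m],\qquad T_*=\Av_*^P(\cW_0)[m],$$
where $\Av_!^P$ and $\Av_*^P$ are the adjoints of forgetting $P$-equivariance. It suffices to show that $T_!\simeq T_*[\dim G_0]$.

Take $B$ as in Lemma~\ref{mic}. Let $\mathcal P$ and $\mathcal I$ be defined like $T_!$ and $T_*$, with the unipotent radical of $B$ in place of $P$. They represent $\Phi$ and $\Phi'$ on complexes smooth along $B$-orbits. These complexes form the derived category of their perverse heart, and the heart is the principal block of the parabolic category $\cO$ for $(M,P)$ \cite[\S\S3.3, 3.5]{BGS}. By Lemma~\ref{mic}, $\mathcal P$ is projective and $\mathcal I$ is injective. The projective cover of a simple object $X$ occurs $\dim\Phi(X)$ times in $\mathcal P$, and its injective hull occurs the same number of times in $\mathcal I$.

If $\Phi(X)\neq0$, the singular support of $X$ contains $T_1^*\cB$. So $\Gamma(\cB,X)$ has the maximal possible Gelfand--Kirillov dimension $m$ \cite{BB}. So has the simple object of the parabolic category corresponding to $X$, since inverting an element of the Weyl group does not change this dimension. Irving's theorem \cite{Ir} says that the projective cover of such a simple object is also its injective hull. Hence $\mathcal P\simeq\mathcal I$.

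We pass from $\mathcal P,\mathcal I$ to $T_!,T_*$ in two steps. First we average over a maximal torus. On monodromic complexes the two averages differ by $[\dim T]$, because a torus is the product of a compact torus and a Euclidean space. Then we average from $B$ to $P$, where they differ by $[2\dim P/B]$. The total shift is $\dim G_0$.
\end{proof}

Let $E_!$ and $E_*$ be the perfect dg-modules corresponding to $K_!$ and $K_*$ under (S2). By construction and rigidity, both $E_*$ and the dual of $E_!$ have cohomology $A$. By (i), the spectral sequence from $\Ext_S(A,S)$ to $H^*(E_!)$ has a single row. So $H^*(E_!)=\Ext_S^c(A,S)[-c]$. By Lemma~\ref{K} this equals $A[\dim G]$, which proves (ii).

\subsection{Proof of (iii)}\label{dagger}
Let $\mathsf W$ be the finite $W$-algebra of $e^\vee$, and let $Q\subset\Gv$ be the centralizer of its $\mathfrak{sl}_2$-triple. We use Losev's exact tensor functor $X\mapsto X_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $\mathsf W$-bimodules (\cite[Theorems 1.3.1 and 4.1.1, \S\S3.3--3.4]{Lo}; see also \cite{Gi1}). It has the following properties.

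(a) A good filtration on $X$ induces a filtration on $X_\dagger$ such that $\gr X_\dagger=\gr X\otimes_S\CC[\Sigma]$, compatibly with products.

(b) If $X$ is supported on $\overline{\OO^\vee}$, then every $Q$-stable sub-bimodule of $X_\dagger$ has the form $Y_\dagger$ for a sub-bimodule $Y\subset X$.

By (a), $\cA_\dagger$ is a filtered algebra with associated graded $A_\Sigma$. By (b), its radical is $Y_\dagger$ for some $Y\subset\cA$. The $\Gv$-stable left ideal $\cA Y$ satisfies $(\cA Y)_\dagger=\cA_\dagger Y_\dagger=Y_\dagger\neq\cA_\dagger$. So $\cA Y=0$ by Theorem~\ref{main}(1), and the radical vanishes.

\section{Proof of Theorem \ref{main}(3)}

\subsection{Modules over $\cA$}
The cover $\tO$ is admissible by assertions (1) and (2). Its maximality rests on the following lemma.

\begin{lem}\label{freemod}
Let $X$ be a Harish-Chandra bimodule with right infinitesimal character $h/2$. Then $\cA\otimes_UX\simeq\cA^{\oplus n}$ as an equivariant left $\cA$-module, for some $n\geq0$.
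\end{lem}
\begin{proof}
By the monoidality in (S1), the right action of $Z(U)$ on $\cA\otimes V$ corresponds under (\ref{dict}) to the action on $\cW\star\IC_V$ of the characteristic classes of the tautological $G$-bundle on $\Gr$. The group $\TT$ acts on the fiber of this bundle at $z^\mu$ through $h+2\mu$. So on the component $M\cdot z^\mu$ the generalized infinitesimal character is $h/2+\mu$.

Suppose that $h/2+\mu=w(h/2)$ for some $w$ in the Weyl group. Then the element $(w,-\mu)$ of the affine Weyl group fixes $h/2$. As $G$ is simply connected, the stabilizer of $h/2$ is generated by reflections, so it is the Weyl group of $M$. Thus $z^\mu\in\cB$. By (\ref{sum}), the summand of $\cA\otimes V$ with generalized right character $h/2$ is therefore a sum of copies of $\cA$.

For a suitable $V$, the module $\cA\otimes_UX$ is a quotient of this summand. The lemma follows, since $\cA$ is simple as an equivariant left module.
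\end{proof}

\subsection{Maximality}
Let $\tO'$ be an admissible cover, with quantization $\cA'$. Let $Y$ and $Y'$ be the fibers of $\tO$ and $\tO'$ over $e^\vee$. They are transitive $Q$-sets. The algebras $\CC[Y]$ and $\CC[Y']$ have no nontrivial grading, so property (a) of \S\ref{dagger} gives $\cA_\dagger=\CC[Y]$ and $\cA'_\dagger=\CC[Y']$.

As $I$ is maximal, both algebras contain the quotient $(U/I)_\dagger$ of $\mathsf W$. So $(U/I)_\dagger=\CC[Y_0]$ for a common quotient $Y_0$ of $Y$ and $Y'$. Applying $\dagger$ to Lemma~\ref{freemod} with $X=\cA'$, we get
$$\CC[Y\times_{Y_0}Y']\simeq\CC[Y]^{\oplus n}$$
as $Q$-equivariant $\CC[Y]$-modules. Thus the stabilizer of a point $y\in Y$ acts trivially on the nonempty fiber of $Y\times_{Y_0}Y'$ over $y$. In particular it fixes a point of $Y'$. This gives a $Q$-map $Y\to Y'$, and hence a map of covers $\tO\to\tO'$.

\subsection{The Levi case}
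Let $e$ be regular in $L$, with the triple chosen in $\Lie L$, and put $\mathcal X=\Gv/P_L^\vee$. The open orbit in $T^*\mathcal X$ has the same ring of functions as $T^*\mathcal X$. It covers the Richardson orbit, which is $\OO^\vee$ by \cite[Appendix]{BV}.

The algebra of differential operators on half-densities on $\mathcal X$ has associated graded $\CC[T^*\mathcal X]$ and infinitesimal character $h/2$. The kernel of its comoment map is a prime ideal contained in $I$ and has the same associated variety, so it equals $I$. Thus this cover is admissible, and $\CC[T^*\mathcal X]\subset A$.

The multiplicity of $V^*$ in $\CC[T^*\mathcal X]$ is $\dim V^{L^\vee}$, by the vanishing of the higher cohomology of $\cO_{T^*\mathcal X}$. It remains to show that $\dim A(\IC_V)=\dim V^{L^\vee}$. As $A$ is evenly graded, this dimension is the Euler characteristic of (\ref{adj}).

The connected center $Z$ of $L$ preserves $O_t$ and $\chi$, and $O_t^Z$ is the analogous orbit for $L$. By $Z$-equivariant localization, the Euler characteristic does not change if we replace $O_t$ by $O_t^Z$ and $\IC_V$ by its hyperbolic localization to $\Gr_L$. On the neutral component of $\Gr_L$ the latter is the Satake sheaf of $V|_{L^\vee}$, with no shift \cite{MV}. For the derived group of $L$ and its regular orbit, the dual orbit is $\{0\}$, so the algebra (\ref{defA}) is $\CC$ by assertion (2). Hence the Euler characteristic is $\dim V^{L^\vee}$. This completes the proof of Theorem~\ref{main}.

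\end{document}
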